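\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\re}{{\mathbb R}}
\newcommand{\g}{{\rm g}}
\newcommand{\m}{{\rm m}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\Lb}{{\underline L}}
\newcommand{\Mb}{{\overline M}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Op}{\operatorname{Op}}

\begin{document}

\title[Strichartz estimates under Ricci curvature bounds]{Strichartz estimates on rough spacetimes\\ under Ricci curvature bounds}
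\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Strichartz estimates with no loss of derivatives, in every dimension, for Lorentzian metrics with $\partial\g\in L^2_tC^\alpha_x$ and $\Ric(\g)\in L^1_tC^\alpha_x$, where $\alpha>0$ is arbitrary. No bound is placed on the second derivatives of the metric or on its Weyl curvature. In particular the estimates hold on every $C^{1,\alpha}$ solution of the Einstein vacuum equations, although they fail for general $C^{1,\alpha}$ metrics. For $\alpha=0$, which includes Lipschitz vacuum spacetimes, they hold with an arbitrarily small loss. An example shows that some loss is necessary if the Ricci tensor is merely bounded.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\g$ is a continuous Lorentzian metric on $(-2,2)\times B_2\subset\re^{1+n}$, where $n\ge2$. We write $x^0=t$, let $a,b,c,d$ run from $0$ to $n$ and $i,j$ from $1$ to $n$, and use $\partial$ for the space-time gradient. Our hypotheses are that, for some $C_0<\infty$ and $0\le\alpha<1$,
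\begin{gather}
|\g_{ab}|+|\g^{ab}|\le C_0,\qquad \g_{ij}\xi^i\xi^j\ge C_0^{-1}|\xi|^2,\label{hyp1}\\
\|\partial\g\|_{L^2_tC^\alpha_x}+\|\Ric(\g)\|_{L^1_tC^\alpha_x}\le C_0.\label{hyp2}
\end{gather}
Here $C^0$ is to be read as $L^\infty$. The bound on $\partial\g$ defines the Ricci tensor as a distribution, and \eqref{hyp2} asks that this distribution be a function. No gauge condition is imposed.

We call $(s,q,r)$ \emph{admissible} if $2\le q\le\infty$, $2\le r<\infty$, and
\begin{equation}\label{adm}
\frac1q+\frac nr=\frac n2-s,\qquad \frac1q\le\frac{n-1}2\Bigl(\frac12-\frac1r\Bigr).
\end{equation}
This includes the endpoint $q=2$, $r=\frac{2(n-1)}{n-3}$ for $n\ge4$. In the following statements $u$ is a smooth function on $[-1,1]\times\re^n$ that vanishes for $|x|\ge1$, and $\la D\ra=(1-\Delta_x)^{1/2}$.

\begin{theorem}[\textbf{Strichartz estimates}]\label{thm:main}
Suppose that \eqref{hyp1} and \eqref{hyp2} hold with $\alpha>0$, and that $(s,q,r)$ is admissible. Then
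\begin{equation}\label{strich}
\|\la D\ra^{-s}\partial u\|_{L^q_tL^r_x}\le C\bigl(\|\partial u(0,\cdot)\|_{L^2}+\|\Box_\g u\|_{L^1_tL^2_x}\bigr),
\end{equation}
where $C$ depends only on $n,\alpha,C_0,q,r$.
\end{theorem}

\begin{theorem}[\textbf{Bounded Ricci curvature}]\label{thm:lip}
If \eqref{hyp1} and \eqref{hyp2} hold with $\alpha=0$, then for every $\sigma>0$ the estimate \eqref{strich} holds with $\la D\ra^{-s}$ replaced by $\la D\ra^{-s-\sigma}$, and with $C$ depending also on $\sigma$.
\end{theorem}

By regularization these estimates pass to solutions of finite energy. By a partition of unity they pass to spacetimes $[0,T]\times\Sigma$ with $\Sigma$ compact. The case of most interest is the following.

\begin{corollary}
Let $\g$ satisfy \eqref{hyp1} and be a weak solution of $\Ric(\g)=\Lambda\g$, with $\Lambda\in\re$. If $\g\in C^{1,\alpha}$ for some $\alpha>0$, then \eqref{strich} holds for all admissible triples. If $\g$ is Lipschitz, it holds with an arbitrarily small loss of derivatives.
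\end{corollary}

The H\"older condition on the Ricci tensor in Theorem \ref{thm:main} cannot be replaced by boundedness.

\begin{theorem}[\textbf{Necessity of a loss}]\label{thm:counter}
Let $n\ge3$, and let $(s,q,r)$ be admissible, with $q<\infty$ and equality in the second condition of \eqref{adm}. There are smooth metrics $\g_k$, converging to the Minkowski metric in $C^{1,\alpha}$ for every $\alpha<1$ and with $\sup_k\|\Ric(\g_k)\|_{L^\infty}<\infty$, for which the best constant in \eqref{strich} is at least $c\,k^{1/(2q)}$.
\end{theorem}

For the flat metric, \eqref{strich} originates with Strichartz \cite{Str}, and the endpoint is due to Keel and Tao \cite{KT}. For smooth metrics see \cite{MSS}. Smith \cite{Sm} treated $C^{1,1}$ metrics for $n=2,3$, and Tataru \cite{T1,T2} treated all dimensions, under the weaker condition $\partial^2\g\in L^1_tL^\infty_x$. In general two derivatives are needed, as was shown by Smith and Sogge \cite{SS}. For metrics of class $C^\nu$ with $1\le\nu<2$, Tataru's estimates lose $\frac{2-\nu}{2+\nu}\cdot\frac1q$ derivatives, and this is sharp by Smith and Tataru \cite{ST1}. Thus a Lipschitz metric can cost $\frac1{3q}$ derivatives. Since those examples have Ricci tensor in $C^{\nu-2}$, they also show that no H\"older norm of $\Ric$ of negative order would suffice in Theorem \ref{thm:lip}. For Lipschitz coefficients of a special algebraic form see \cite{FM}.

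Two lines of work replace regularity in coordinates by information on curvature. Chen and Smith \cite{CS} proved the lossless estimates for static metrics $-dt^2+\g_0$, where $\g_0$ has bounded sectional curvature. They use the curvature twice. In harmonic coordinates the Ricci bound puts $\partial^2\g_0$ in $BMO$, so that for waves of frequency $\lambda$ the part of the metric above frequency $\lambda^{1/2}$ is a perturbation. The bound on the full tensor then controls Jacobi fields. Neither step is available under \eqref{hyp2}. In Lorentzian signature the Ricci equation is hyperbolic and gains no regularity, as one sees from plane gravitational waves with a $C^{1,\alpha}$ profile, or from the impulsive waves of \cite{LR}.

The second line comes from quasilinear wave equations, beginning with \cite{BC,T2}. Klainerman and Rodnianski \cite{KR1,KR2} controlled null hypersurfaces by the Ricci tensor, using the Raychaudhuri equation and elliptic estimates on their sections, as in \cite{CK}. They obtained Strichartz estimates on vacuum spacetimes of class $H^{2+}$ for $n=3$. Smith and Tataru \cite{ST2} treated solutions of general quasilinear equations for $n\le5$; see also Wang \cite{W}. Szeftel \cite{Sz} proved Strichartz estimates for the plane wave parametrix used in the bounded $L^2$ curvature theorem \cite{KRS}. These arguments rely on $L^2$-based Sobolev bounds for the metric, of order at least $\frac{n+1}2$. Theorem \ref{thm:main} shows that for the linear estimate such bounds are unnecessary: the norm $\|\partial\g\|_{L^2C^\alpha}$ and the Ricci tensor suffice, in all dimensions and for all admissible exponents.

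The proof has two main steps. The first is to show that the solution $\varphi(t,x,\xi)$ of the eikonal equation has H\"older continuous second derivatives. Thus $\varphi$ is a full derivative smoother than $\g$. For the components of the Hessian tangent to a null hypersurface, a gain of this kind is the mechanism of \cite{KR2,ST2}. We need all components, and obtain them from one estimate for the integral of $\partial_x^2\g$ along a null geodesic.

The second step converts this regularity into a parametrix. The high frequencies of $\g$ are not a perturbation, so they must be kept in the phase. On the other hand $\varphi$ is too rough in $\xi$ for the usual $L^2$ theory. We therefore smooth the part of $\varphi$ that has $x$-frequency $\mu\ge\lambda^{1/2}$ in the variable $\xi$, at a scale close to $\mu/\lambda$. This scale is fine enough to preserve the eikonal equation up to $o(\lambda^{-1})$, and coarse enough to give almost orthogonality in any dimension. Phases whose angular regularity is tied to their frequency occur in other settings, for example in \cite{RT} and in the parametrix behind \cite{KRS}. The commutator estimate that we use is of the type found in \cite{CET}.

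We do not treat the squarefunction estimate of \cite{CS}, nor source terms in dual Strichartz spaces. The lossless theorem of \cite{CS} is not a special case of Theorem \ref{thm:main}, since there the curvature is only bounded. Theorem \ref{thm:counter} shows that their bound on the full curvature tensor has no lossless Lorentzian analogue involving the Ricci tensor alone.

In Section \ref{sec:red} we pass to a class of smooth model metrics on $[0,1]\times\re^n$, and then to a first order equation at a single frequency. Section \ref{sec:xray} contains the estimate along null geodesics, which is the only place where the structure of the Ricci tensor is exploited. In Section \ref{sec:eik} we deduce the regularity of $\varphi$. In Section \ref{sec:par} we construct the parametrix and bound its error. In Section \ref{sec:disp} we prove its dispersive estimate at unit time separation, and obtain the Strichartz estimates by using a different parametrix on each square of a Whitney decomposition. Section \ref{sec:counter} contains the proof of Theorem \ref{thm:counter}.

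\section{Preliminaries and reduction to a model metric}\label{sec:red}

This section reduces Theorems \ref{thm:main} and \ref{thm:lip} to Proposition \ref{prop:half}. Simply cutting off the metric would destroy the bound on its Ricci tensor, so we cut off each dyadic piece separately. We write $\m$ for the Minkowski metric, $D=-i\partial$, and
$$
\cP_\g=(\g^{00})^{-1}\g^{ab}D_aD_b .
$$
The small constant $c_0$ will depend only on $n$ and on the exponent in Definition \ref{def:model}.

\subsection{Model metrics}
For a symmetric tensor $h$ set
\begin{gather*}
\cR_{acbd}(h)=\tfrac12\bigl(\partial_c\partial_bh_{ad}+\partial_a\partial_dh_{cb}-\partial_c\partial_dh_{ab}-\partial_a\partial_bh_{cd}\bigr),\\
\Ric'_\g(h)_{ab}=\g^{cd}\,\cR_{acbd}(h).
\end{gather*}
Then $\Ric(\g)=\Ric'_\g(\g)+Q$, where $Q$ is quadratic in $\partial\g$ with coefficients smooth in $\g$.

\begin{definition}\label{def:model}
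Let $0<\alpha<1$, and let $M\ge0$ be continuous on $[0,1]$. A metric $\g$ on $[0,1]\times\re^n$ is a \emph{model metric} with exponent $\alpha$ and majorant $M$ if $|\g-\m|\le c_0$ and $\g=\m+\sum_{k=0}^Kh_k$. Here $K$ is finite, and the $h_k$ are smooth, compactly supported, and satisfy
\begin{equation}\label{model}
\begin{split}
|\partial_x^l\partial h_k|&\le2^{k(l-\alpha)}M(t),\qquad l=0,1,2,\\
|\Ric'_\g(h_k)|&\le2^{-k\alpha}M(t)^2.
\end{split}
\end{equation}
\end{definition}

No constant below depends on $K$ or on the supports. A model metric satisfies $\|\partial\g(t)\|_{C^\alpha}\lesssim M(t)$. If $[t_1,t_1+\tau]\subset[0,1]$, then $\g(t_1+\tau t,\tau x)$ is a model metric with majorant $\tau M(t_1+\tau t)$. The $L^2$ norm of this majorant is at most $\tau^{1/2}\|M\|_{L^2}$.

We note that if $|\partial w(t,x)|\le M(t)$, then for $\varrho=|t-t'|+|x-x'|\le1$,
\begin{equation}\label{half}
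|w(t,x)-w(t',x')|\lesssim\|M\|_{L^2}\,\varrho^{1/2}.
\end{equation}
To see this, pass from $x$ to $x'$ at a time within $\varrho$ of $t$ at which $M\le\varrho^{-1/2}\|M\|_{L^2}$. In particular \eqref{hyp2} controls the modulus of continuity of $\g$.

Since $\partial\g\in L^1L^\infty$, the energy inequality bounds $\|\partial u\|_{L^\infty L^2}$ and $\|\cP_\g u\|_{L^1L^2}$ by the right side of \eqref{strich}. It also controls commutators with a partition of unity. Cover $[-1,1]\times\overline{B_1}$ by small boxes. In each box, make an affine change of variables that preserves the time foliation, and multiply $\g$ by a constant, so that $\g=\m$ at one point. We may then assume that \eqref{hyp1}, \eqref{hyp2} and $|\g-\m|\le c_0$ hold on $(-1,2)\times B_4$, and that $u$ is a smooth function on $[0,1]\times\re^n$ supported in $[0,1]\times B_1$. It suffices to prove
\begin{equation}\label{local}
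\|\la D\ra^{-s-\sigma}\partial u\|_{L^qL^r}\lesssim\|\partial u\|_{L^\infty L^2}+\|\cP_\g u\|_{L^1L^2},
\end{equation}
where $\sigma=0$ if $\alpha>0$.

\begin{lemma}\label{lem:ext}
Let $\g$ be as just described. Put $\alpha'=\alpha/2$ if $\alpha>0$, and let $\alpha'\in(0,1)$ be arbitrary if $\alpha=0$. For each $K$ there is a model metric $\tilde\g$ with exponent $\alpha'$ such that
$$
\|\tilde\g-\g\|_{L^1L^\infty([0,1]\times B_1)}\lesssim2^{-K}.
$$
Its majorant satisfies $\|\tilde M\|_{L^2}\lesssim1$ if $\alpha>0$, and $\|\tilde M\|_{L^2}\lesssim2^{2K\alpha'}$ if $\alpha=0$.
\end{lemma}

\begin{proof}
Let $M(t)=1+\|\partial\g(t)\|_{C^\alpha}+\|\Ric(\g)(t)\|_{C^\alpha}^{1/2}$, so that $\|M\|_{L^2}\lesssim1$. Integration in $t$ gives $\sup_t\|\g(t)\|_{C^\alpha}\lesssim1$.

The tensor $\cR_{acbd}$ is antisymmetric in $(a,c)$ and in $(b,d)$. Up to these symmetries, the only components that contain two time derivatives are the $\cR_{i0j0}$. In $\Ric'_\g(\g)_{ij}$ this component occurs with the nonvanishing coefficient $\g^{00}$, and all other terms contain a spatial derivative. Solving for it, we obtain
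\begin{equation}\label{riem}
\cR(\g)=\partial_jZ^j+F,\qquad\|Z(t)\|_{C^\alpha}\lesssim M(t),\quad\|F(t)\|_{C^\alpha}\lesssim M(t)^2.
\end{equation}

Let $G_k$ be the convolution in $x$ of $\g$ with $2^{kn}\theta(2^kx)$, where $0\le\theta\in C_c^\infty(B_1)$ has integral one. On $|x|<3$ put $f_0=G_0-\m$ and $f_k=G_k-G_{k-1}$. Then
\begin{gather*}
|f_k|\lesssim2^{-k}M,\qquad|\partial_x^l\partial f_k|\lesssim2^{k(l-\alpha)}M,\\
|\cR(f_k)|\lesssim2^{k(1-\alpha)}M+2^{-k\alpha}M^2.
\end{gather*}
We claim that $|\Ric'_\g(f_k)|\lesssim2^{-k\alpha}M^2$. For $k=0$ this is clear. For $k\ge1$ write $f_k=\theta_k*\g$, where $\int\theta_k=0$. Then $\Ric'_\g(f_k)_{ab}(x)$ equals
$$
\theta_k*(\Ric(\g)-Q)_{ab}(x)+\int\theta_k(x-y)\bigl(\g^{cd}(x)-\g^{cd}(y)\bigr)\cR_{acbd}(\g)(y)\,dy.
$$
The first term is $O(2^{-k\alpha}M^2)$. In the second we insert \eqref{riem}, replace $Z(y)$ by $Z(y)-Z(x)$, and integrate by parts. This gives the same bound.

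Choose $\chi_k\in C_c^\infty(B_3)$ with values in $[0,1]$, equal to one on $B_1\cup\supp\chi_{k+1}$, and with $|\partial_x^l\chi_k|\lesssim(1+k)^{2l}$. Set $h_k=\chi_kf_k$ and $\tilde\g=\m+\sum_{k\le K}h_k$. At each point $\tilde\g$ is a convex combination of $\m$ and the $G_k$, so $|\tilde\g-\m|\le c_0$. On $B_1$ it equals $G_K$. On $\supp\chi_k$, with $1\le k\le K$, only the $G_i$ with $i\ge k-1$ occur. Hence $|\tilde\g-\g|\lesssim\min(1,2^{-k}M)$ on $\supp\chi_k$, and this is trivially true for $k=0$. It follows that
$$
|\Ric'_{\tilde\g}(h_k)|\lesssim(1+k)^42^{-k\alpha}M^2,\qquad
|\partial_x^l\partial h_k|\lesssim(1+k)^62^{k(l-\alpha)}M
$$
for $l\le2$. This gives \eqref{model} for almost every $t$, with exponent $\alpha'$ and a majorant of the stated size.

Finally we mollify the $h_k$ in $t$. Since $\tilde\g$ is uniformly continuous and $\cR(h_k)\in L^1L^\infty$, the commutator of the mollifier with $\tilde\g^{cd}$, applied to $\cR(h_k)$, tends to zero in $L^1L^\infty$. So if the mollification scale is small enough, the least majorant of the resulting smooth metric obeys the same bound. This majorant is continuous.
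\end{proof}

\subsection{Reduction to a single frequency}

\begin{proposition}\label{prop:dyadic}
Let $\g$ be a model metric with majorant $M$, and let $(s,q,r)$ be admissible. If the spatial Fourier transform of $u$ is supported in $\frac12\lambda\le|\xi|\le2\lambda$, then
$$
\|\partial u\|_{L^qL^r}\lesssim\lambda^s\bigl(1+\|M\|_{L^2}\bigr)\bigl(\|\partial u\|_{L^\infty L^2}+\|\cP_\g u\|_{L^1L^2}\bigr).
$$
\end{proposition}

We show that this implies \eqref{local}. Let $u=\sum_{\lambda\ge1}\Delta_\lambda u$ be a Littlewood--Paley decomposition in $x$. The lowest piece is handled by Bernstein's inequality. By Coifman and Meyer \cite{CM}, the commutator of a Lipschitz function with an operator in $\Op S^1_{1,0}$ is bounded on $L^2$. Apply this to $\sum\pm\Delta_\lambda\partial_j$ and average over the signs. Since the coefficient of $D_t^2$ in $\cP_{\tilde\g}$ is one, we get
\begin{equation}\label{comm}
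\sum_\lambda\|[\cP_{\tilde\g},\Delta_\lambda]u(t)\|_{L^2}^2\lesssim\tilde M(t)^2\|\partial u(t)\|_{L^2}^2.
\end{equation}

Suppose that $\alpha>0$. The energy inequality and Proposition \ref{prop:dyadic} give
$$
\lambda^{-s}\|\partial\Delta_\lambda u\|_{L^qL^r}\lesssim\|\partial\Delta_\lambda u(0)\|_{L^2}+\|\cP_{\tilde\g}\Delta_\lambda u\|_{L^1L^2}.
$$
We square and sum, using \eqref{comm}, Minkowski's inequality, and the Littlewood--Paley inequality. This proves \eqref{local} with $\tilde\g$ in place of $\g$, uniformly in $K$. Now let $K\to\infty$.

Suppose that $\alpha=0$. Take $\alpha'=\sigma/5$, assuming as we may that $\sigma<1$, and take $2^K=\lambda$. The function $(\cP_{\tilde\g}-\cP_\g)u$ is a sum of terms
$$
w\,\partial_j\partial u=\partial_j(w\,\partial u)-(\partial_jw)\,\partial u,
$$
where $\lambda\|w\|_{L^1L^\infty}+\|\partial_xw\|_{L^1L^\infty}\lesssim\lambda^{2\alpha'}$ on the support of $u$. With \eqref{comm}, this bounds $\|\cP_{\tilde\g}\Delta_\lambda u\|_{L^1L^2}$ by $\lambda^{2\alpha'}$ times the right side of \eqref{local}. Proposition \ref{prop:dyadic} then gives a total loss of $\lambda^{4\alpha'}$, and we can sum over $\lambda$.

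From here through Section \ref{sec:disp}, $\g$ is a model metric and $\alpha$ is its exponent. In proving Proposition \ref{prop:dyadic} we may assume that $\|M\|_{L^2}\le c_0$. Indeed, the general case follows by dividing $[0,1]$ into $O(1+\|M\|_{L^2}^2)$ equal intervals and rescaling each, since $q\ge2$. By Bernstein's inequality we may also assume equality in the second condition of \eqref{adm}, so that
$$
s=\frac{n+1}2\Bigl(\frac12-\frac1r\Bigr).
$$

\subsection{Reduction to a first order equation}
Factor the symbol of $\cP_\g$ as $(\xi_0+p_+)(\xi_0+p_-)$, where $p_\pm(t,x,\xi)$ is close to $\pm|\xi|$. We have $p_-(t,x,\xi)=-p_+(t,x,-\xi)$, and
$$
p(t,x,\xi):=p_+(t,x,\xi)=H(\g(t,x),\xi),
$$
where $H$ is smooth and homogeneous of degree one in $\xi$.

Fix real radial functions $\psi_1,\dots,\psi_4\in C_c^\infty(\re^n\setminus0)$ such that $\psi_1=1$ on $\frac12\le|\xi|\le2$ and $\psi_{l+1}=1$ near $\supp\psi_l$. Write $\Op(b)=b(t,x,D_x/\lambda)$ and $\Psi_l=\Op(\psi_l)$.

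Consider symbols with $\xi$-support in a fixed compact set, such that each $\partial_\xi^lb$ is $O(1)$ and each $\partial_x\partial_\xi^lb$ is $O(M(t))$. The kernel of $\Op(b)$ is $O\bigl(\lambda^n\la\lambda(x-y)\ra^{-N}\bigr)$ for all $N$. By Schur's test, $\Op(b)$ is bounded on every $L^r$, and in the $L^2$ operator norm
\begin{equation}\label{calc}
\|\Op(b)^*-\Op(\bar b)\|+\|\Op(b_1)\Op(b_2)-\Op(b_1b_2)\|\lesssim\lambda^{-1}M(t).
\end{equation}
Define bounded self-adjoint operators
$$
P_\pm(t)=\tfrac12\lambda\bigl(\Op(p_\pm\psi_4)+\Op(p_\pm\psi_4)^*\bigr).
$$
Let $P=P_+$, and let $E(t,t')$ be the unitary propagator for $D_t+P(t)$.

\begin{proposition}\label{prop:half}
If $\|M\|_{L^2}\le c_0$, then for all $\lambda>0$,
$$
\|\Psi_1E(t,0)f\|_{L^qL^r}\lesssim\lambda^s\|f\|_{L^2}.
$$
\end{proposition}

This implies Proposition \ref{prop:dyadic}. By complex conjugation the same bound holds for $P_-$. Put $v_\pm=(D_t+P_\mp)u$. From \eqref{calc} and $\|\partial_tP_\pm\|\lesssim\lambda M$ we get
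$$
\|(D_t+P_\pm)v_\pm-\cP_\g u\|_{L^2}\lesssim M(t)\|\partial u\|_{L^2}.
$$
Duhamel's formula therefore gives the desired bound for $\Psi_1v_\pm$. Since $|\g-\m|\le c_0$, at each time
$$
\bigl\|\Psi_1(v_--v_+)-2|D_x|u\bigr\|_{L^r}\lesssim c_0\lambda\|u\|_{L^r}.
$$
For small $c_0$ this controls $\lambda\|u\|_{L^r}$, and hence $\|\partial_xu\|_{L^r}$. Finally, $D_tu=\Psi_1v_+-\Psi_1P_-u$.

\section{Integrals of the metric along null geodesics}\label{sec:xray}

The variation of the null geodesic flow is driven by $\partial_x^2\g$, whose $k$th dyadic piece has size $2^{k(1-\alpha)}M$. In this section we show that integration along a null geodesic gains a factor $2^{-k}$, up to a logarithm.

Let $\varphi$ be a smooth solution on $I\times\re^n$, where $I=[t_1,t_2]\subset[0,1]$, of
\begin{equation}\label{eik}
\partial_t\varphi+p(t,x,\partial_x\varphi)=0.
\end{equation}
Write
$$
\omega=\partial_x\varphi,\qquad L=\partial_t+p_\xi(t,x,\omega)\cdot\partial_x .
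$$
The field $L$ is a multiple of the $\g$-gradient of $\varphi$. It is null, and is both tangent and normal to the level sets of $\varphi$. Its integral curves will be called rays. Differentiating \eqref{eik} gives $L\omega=-p_x=O(M)$.

By a \emph{coefficient} we mean a smooth function of $(\g,\omega)$, taken from a fixed finite list. The letter $\kappa$ will denote any coefficient. Let $H_\g$ be the derivative of $H$ in the metric. If we differentiate the relation $\g^{ab}\xi_a\xi_b=0$, where $\xi_0=-H$, in the direction of a tensor $h$, we find that
\begin{equation}\label{Hg}
H_\g(\g,\omega)[h]=\kappa\,h_{ab}L^aL^b.
\end{equation}

\begin{theorem}\label{thm:xray}
Suppose that $|\omega-\xi|\lesssim c_0$ for a fixed unit vector $\xi$, and that $|\partial_x^2\varphi|\le N(t)$, where $N\ge M$. Then along every ray,
$$
\Bigl|\int_IH_\g(\g,\omega)[\partial_i\partial_jh_k]\,dt\Bigr|\lesssim\mathcal E,
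$$
where
$$
\mathcal E=(1+k)\,2^{-k\alpha}\Bigl(M(t_1)+M(t_2)+\int_I(1+N)M\,dt\Bigr).
$$
\end{theorem}

\begin{proof}
Write $h=h_k$, and rotate so that $\xi$ points along the $x_n$ axis. For vectors $U,V,W,X$ put
$$
h_{UV,WX}=U^aV^bW^cX^d\,\partial_c\partial_dh_{ab}.
$$
The vectors are not differentiated in this notation. By \eqref{Hg} and polarization, it suffices to estimate the integral along the ray of $f=\kappa\,h_{LL,XX}$, where $X$ is a constant spatial vector with $|X-\xi|\le\frac12$.

\smallskip\noindent\emph{The frame.}
Let $x(t)$ be the ray, and let $\Sigma$ be the level set of $\varphi$ that contains it. Then $\Sigma$ is a graph over $(t,x')$, where $x'=(x_1,\dots,x_{n-1})$. On $\Sigma$ we use coordinates $(t,y)$, with $y=x'-x'(t)$. Let $\partial_A$, $1\le A\le n-1$, be the coordinate fields for $y$. Every coefficient satisfies
$$
|L\kappa|+|\partial_A\kappa|\lesssim N.
$$
Also $L=\partial_t+\ell^A\partial_A$, where $\ell(t,0)=0$ and $|\partial_y\ell|\lesssim N$.

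Since $\g(X,L)\approx1$, there is a null vector $\Lb$ in the span of $X$ and $L$ with $\g(L,\Lb)=-1$. The vectors $e_A=\partial_A+\g(\partial_A,\Lb)L$ are orthogonal to $L$ and $\Lb$. Put $\gamma_{AB}=\g(e_A,e_B)=\g(\partial_A,\partial_B)$, which is close to $\delta_{AB}$. Then
\begin{equation}\label{frame}
\g^{-1}=\gamma^{AB}e_A\otimes e_B-L\otimes\Lb-\Lb\otimes L.
\end{equation}
The components of all these objects are coefficients. A capital subscript on $h$ or on $\Ric'=\Ric'_\g(h)$ refers to $e_A$. Repeated capital subscripts are contracted with $\gamma^{-1}$.

\smallskip\noindent\emph{The test functions.}
Let $\theta\in C_c^\infty(B_1)$ be a radial function on $\re^{n-1}$ with integral one, and let $\theta_\varrho=\varrho^{1-n}\theta(\cdot/\varrho)$. A radial function in $C_c^\infty(B_1)$ with integral zero is the Laplacian of a function in $C_c^\infty(B_1)$. So $\theta_{1/2}-\theta_1=\Delta\chi_1$ with $\chi_1\in C_c^\infty(B_1)$. The function
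$$
\chi_0(y)=\sum_{0\le i<2k}2^{i(n-3)}\chi_1(2^iy)
$$
satisfies
$$
\Delta\chi_0=\theta_{4^{-k}}-\theta_1,\qquad\|\partial^2\chi_0\|_{L^1}+\bigl\||y|\,\partial^3\chi_0\bigr\|_{L^1}\lesssim k.
$$
Let $T(t)=\gamma(t,0)^{1/2}$, so that $|\partial_tT|\lesssim N$. Define
$$
\pi_{AB}=\det T\;\partial_A\partial_B\bigl(\chi_0(Ty)\bigr),\qquad\Theta=\det T\;\theta_{4^{-k}}(Ty).
$$
With $\tr\pi=\gamma^{AB}\pi_{AB}$, we have $\Theta=\tr\pi+\psi$, where
$$
\psi=\det T\;\theta_1(Ty)+\bigl(\gamma^{AB}(t,0)-\gamma^{AB}(t,y)\bigr)\pi_{AB}.
$$
Both $|\gamma(t,y)-\gamma(t,0)|$ and $|\ell(t,y)|$ are $O(N|y|)$. Hence, with norms taken in $y$,
\begin{equation}\label{test}
\begin{split}
\|\pi\|_{L^1}+\|\psi\|_{L^1}&\lesssim1+k,\\
\|L\pi\|_{L^1}+\|L\psi\|_{L^1}+\|\partial_y\psi\|_{L^1}&\lesssim(1+k)(1+N).
\end{split}
\end{equation}

By \eqref{model}, $|\partial_yf|\lesssim2^{-k\alpha}M(4^k+2^kN)$. So $\int_If(t,0)\,dt$ differs from $\iint\Theta f\,dy\,dt$ by $O(\mathcal E)$. Write $F\sim F'$ if
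$$
\iint(F-F')\,dy\,dt=O(\mathcal E).
$$
We must show that $\psi f\sim0$ and $(\tr\pi)f\sim0$.

\smallskip\noindent\emph{Integration by parts.}
Let $Z$ be any Cartesian component of $\partial h$, so that $|Z|\le2^{-k\alpha}M$. Let $w$ be $\psi$ or a component of $\pi$. We have the following rules:
\begin{gather}
\kappa\,w\,\Ric'_{ab}\sim0,\qquad\kappa\,w\,LZ\sim0,\label{r1}\\
\kappa\,\psi\,e_AZ\sim0,\label{r2}\\
\kappa\,\pi_{AB}\,e_CZ\sim\kappa\,\pi_{CB}\,e_AZ.\label{r3}
\end{gather}
The first part of \eqref{r1} follows from \eqref{model}. The second follows from \eqref{test} on integrating by parts along $L$, which produces the boundary terms in $\mathcal E$. By \eqref{r1} we may replace $e_A$ by $\partial_A$ in the other two rules. Then \eqref{r2} follows from \eqref{test} on integrating by parts in $y$. In \eqref{r3}, the terms where the derivative falls on $\pi$ cancel because $\partial_C\pi_{AB}=\partial_A\pi_{CB}$. The terms where it falls on $\kappa$ are $O(\mathcal E)$.

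\smallskip\noindent\emph{The Ricci tensor.}
Write $\equiv$ for equality modulo terms $\kappa\,LZ$. Since $X$ lies in the span of $L$ and $\Lb$, we have $f\equiv\kappa\,h_{LL,\Lb\Lb}$. Put
$$
Y_{AB}=h_{LA,\Lb B}-h_{L\Lb,AB},\qquad S=h_{AB,AB}-h_{AA,BB}.
$$
Inserting \eqref{frame} into the definition of $\Ric'$ gives
\begin{align}
2\Ric'_{L\Lb}&\equiv Y_{AA}-h_{LL,\Lb\Lb},\label{ric1}\\
2\Ric'_{AB}&\equiv h_{CA,BC}+h_{CB,AC}-h_{AB,CC}-h_{CC,AB}-Y_{AB}-Y_{BA}.\label{ric2}
\end{align}
By \eqref{ric1} and \eqref{r1}, we may replace $f$ by $\kappa\,Y_{AA}$. Each term of $Y_{AA}$ has the form $\kappa\,e_AZ$, so \eqref{r2} gives $\psi f\sim0$.

Now contract \eqref{ric2} with $\kappa\,\pi_{AB}$. Rule \eqref{r3} lets us exchange an index of $\pi$ with a capital derivative index. Suppressing the factor $\kappa$, we get
\begin{gather*}
\pi_{AB}h_{CA,BC}\sim(\tr\pi)\,h_{CA,AC},\qquad\pi_{AB}h_{CC,AB}\sim(\tr\pi)\,h_{CC,AA},\\
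\pi_{AB}h_{AB,CC}\sim\pi_{CB}h_{AB,AC}\sim(\tr\pi)\,h_{AB,AB},\qquad\pi_{AB}Y_{AB}\sim(\tr\pi)\,Y_{AA}.
\end{gather*}
Together with \eqref{r1}, these show that
$$
\kappa\,(\tr\pi)(S-2Y_{AA})\sim0.
$$
On the other hand, the trace of \eqref{ric2} is $\Ric'_{AA}\equiv S-Y_{AA}$, and so
$$
\kappa\,(\tr\pi)(S-Y_{AA})\sim0.
$$
Subtracting gives $\kappa\,(\tr\pi)Y_{AA}\sim0$, which completes the proof.
\end{proof}

\section{Estimates for solutions of the eikonal equation}\label{sec:eik}

We now show that the solution of \eqref{eik} with data $\varphi(t_0,x,\xi)=x\cdot\xi$ exists on $[0,1]$ and is of class $C^{2,\beta}$ in $(x,\xi)$. In this section and the next we assume that
\begin{equation}\label{norm}
\|M\|_{L^2}\le\e\le2c_0,\qquad M(t_0)\le\e\le2M(t)\quad\text{for all }t.
\end{equation}
Starting from a majorant with norm at most $\e/2$, we can arrange this by adding $\e/2$ to it and letting $t_0$ be a point where it is smallest. Put
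$$
\Mb(t)=1+M(t),\qquad\beta=\alpha/8.
$$

\begin{theorem}\label{thm:eik}
The solution $\varphi$ exists and is smooth on $[0,1]\times\re^n\times(\re^n\setminus0)$. For $\xi$ in a fixed compact annulus,
\begin{gather}
|\varphi_{xx}|\lesssim M(t),\qquad|\varphi_x-\xi|+|\varphi_{x\xi}-\mathrm I|\lesssim\e,\qquad|\varphi_\xi-x|\lesssim1,\label{e1}\\
\bigl|\varphi_{\xi\xi}+(t-t_0)\,\partial_\xi^2|\xi|\bigr|\lesssim c_0.\label{e2}
\end{gather}
With H\"older norms taken in $(x,\xi)$,
\begin{equation}\label{e3}
\|\varphi_x(t)\|_{C^{1/2}}+\|\varphi_{x\xi}(t)\|_{C^\beta}\lesssim1,\qquad\|\varphi_{xx}(t)\|_{C^\beta}\lesssim\Mb(t).
\end{equation}
\end{theorem}

\begin{proof}
For the existence and the first bound in \eqref{e1}, we may assume by homogeneity that $|\xi|=1$. Wherever $\varphi$ exists, the equation $L\omega=O(M)$ gives $|\omega-\xi|\lesssim\e$. Differentiate \eqref{eik} twice in $x$ and integrate along a ray. This gives
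\begin{equation}\label{ricc}
\varphi_{xx}(t)=-\sum_kX_k+\int_{t_0}^tQ\,dt',\qquad X_k=\int_{t_0}^tH_\g(\g,\omega)[\partial_x^2h_k]\,dt',
\end{equation}
where $Q$ is a quadratic form in $(\varphi_{xx},\partial_x\g)$ whose coefficients are smooth in $(\g,\omega)$.

Suppose that $\varphi$ exists and satisfies $|\varphi_{xx}|\le C_1M$ on an interval containing $t_0$, where $C_1\ge1$. By Theorem \ref{thm:xray}, \eqref{ricc} and \eqref{norm},
$$
|\varphi_{xx}(t)|\le C_2(1+C_1^2\e)M(t),
$$
with $C_2\ge1$ independent of $C_1$. Take $C_1=4C_2$, and take $c_0$ so small that $C_1^2\e\le1$. The assumed bound then improves by a factor of two. The Jacobian matrix of the ray map solves a linear equation with coefficient $p_{\xi x}+p_{\xi\xi}\varphi_{xx}=O(M)$, so it stays within $O(\e)$ of the identity. The method of characteristics therefore continues the solution to a larger interval. As $\g$ is flat for large $|x|$, a continuity argument gives existence on $[0,1]$, together with
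\begin{equation}\label{Xk}
|\varphi_{xx}|\lesssim M(t),\qquad|X_k|\lesssim(1+k)2^{-k\alpha}M(t).
\end{equation}

Differentiating \eqref{eik} in $\xi$ gives
\begin{gather}
L\varphi_\xi=0,\qquad L\varphi_{\xi\xi}=-\varphi_{x\xi}^{\,T}\,p_{\xi\xi}\,\varphi_{x\xi},\notag\\
L\varphi_{x\xi}=-(p_{x\xi}+\varphi_{xx}p_{\xi\xi})\,\varphi_{x\xi}.\label{mixed}
\end{gather}
These imply the rest of \eqref{e1}. They also imply \eqref{e2}, because $p_{\xi\xi}(t,x,\omega)=\partial_\xi^2|\xi|+O(c_0)$. Since $|\partial\omega|\lesssim M$ and $|\partial_\xi\omega|\lesssim1$, the $C^{1/2}$ bound in \eqref{e3} follows from \eqref{half}.

Now take two points $(x,\xi)$ and $(x',\xi')$ at time $t$, at distance $\varrho\le1$. Follow the corresponding rays to time $t_0$, and use primes for quantities on the second ray. The function $\varphi_\xi$ is constant on rays, $\varphi_{x\xi}$ is close to the identity, and $\varphi_{\xi\xi}$ is bounded. Hence the two rays stay within $O(\varrho)$ of each other. Along them the values of $(\g,\omega)$ differ by $O(\varrho^{1/2})$, and those of $\partial_x\g$ differ by $O(M\varrho^\alpha)$.

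By \eqref{model}, $|X_k-X_k'|\lesssim4^k\varrho^{1/2}$. Take the geometric mean of this bound and \eqref{Xk}, with weights $\frac\alpha4$ and $1-\frac\alpha4$. We get
$$
|X_k-X_k'|\lesssim(1+k)\,2^{-k\alpha/4}\,\Mb(t)\,\varrho^\beta.
$$
So by \eqref{ricc}, the function $w=|\varphi_{xx}-\varphi_{xx}'|$ satisfies
$$
w(t)\lesssim\Mb(t)\varrho^\beta+\Bigl|\int_{t_0}^tMw\,dt'\Bigr|,
$$
and the same holds at every intermediate time. Since $M\Mb\in L^1$, Gronwall's lemma gives $w\lesssim\Mb\varrho^\beta$. The coefficients of \eqref{mixed} on the two rays therefore differ by $O(\Mb\varrho^\beta)$. A second application of Gronwall's lemma gives $|\varphi_{x\xi}-\varphi'_{x\xi}|\lesssim\varrho^\beta$.
\end{proof}

\section{Parametrix for the dyadically localized equation}\label{sec:par}

In this section we smooth $\varphi$ at finitely many scales, and use the result as the phase of an approximate propagator. The curvature hypothesis enters only through Theorem \ref{thm:eik}. We assume that $\lambda$ is large, and often suppress $t$.

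\subsection{The phase function}
Fix an integer $J$ so large that $\delta=1/(2J+4)\le\beta/24$. For $0\le j\le J$ put
$$
\mu_j=\lambda^{\frac12+(j-1)\delta},\qquad\rho_j=\lambda^{-\frac12+(j+1)\delta}.
$$
Then $\rho_0=\mu_0^{-1}$, $\mu_J=\lambda^{1-3\delta}$, and $\rho_J=\lambda^{-\delta}$. Since $\mu_0\ge\lambda^{1/4}$, for $1\le j\le J$ we have
\begin{equation}\label{scales}
\mu_0^{-2-\beta}+\rho_j\,\mu_{j-1}^{-1-\beta}+\mu_J^{-1-\beta}\lesssim\lambda^{-1-\beta/8}.
\end{equation}

Fix a real function in $C_c^\infty(B_1)$ with integral one, whose moments of orders one and two vanish. Let $S^x_\varrho$ and $S^\xi_\varrho$ denote the corresponding mollifiers at scale $\varrho$, acting in $x$ and in $\xi$. Put $S_j=S^x_{1/\mu_j}$, and
$$
\Pi_0=S_0S^\xi_{\rho_0},\qquad\Pi_j=(S_j-S_{j-1})S^\xi_{\rho_j}\quad(j\ge1).
$$
Define
$$
\Phi_j=\Pi_j\varphi,\qquad\Phi=\sum_{j=0}^J\Phi_j.
$$
By the moment conditions, $\Phi(t_0,x,\xi)=x\cdot\xi$. For an amplitude $b(x,\xi)$ set
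$$
W[b]f(x)=\frac1{(2\pi)^n}\int e^{i\lambda\Phi(t,x,\xi/\lambda)}\,b(x,\xi/\lambda)\,\psi_3(\xi/\lambda)\,\hat f(\xi)\,d\xi,
$$
and let $W(t)=W[1]$.

\begin{theorem}\label{thm:par}
We have $W(t_0)=\Psi_3$. In the $L^2$ operator norm, $\|W(t)\|\lesssim1$ and
$$
\int_0^1\|(D_t+P(t))W(t)\|\,dt\lesssim\e+\lambda^{-\beta/16}.
$$
\end{theorem}

Let $N_0=n/\delta$. With the supremum taken over $x\in\re^n$ and over $\xi$ in a fixed annular neighborhood of $\supp\psi_3$, define
$$
\|b\|_j=\sum_{l+m\le N_0}\mu_j^{-l}\rho_j^{\,m}\,\sup|\partial_x^l\partial_\xi^mb|.
$$
Clearly $\|\Pi_jw\|_j\lesssim\|w\|_{L^\infty}$. If $j\ge1$, then $S_j-S_{j-1}$ annihilates affine functions. So for $l=0,1$,
\begin{equation}\label{Pij}
\|\Pi_jw\|_j\lesssim\mu_{j-1}^{-l-\beta}\,\sup_\xi\|\partial_x^lw\|_{C^\beta_x}.
\end{equation}
Theorem \ref{thm:eik} now gives, for all $j$,
\begin{equation}\label{ph1}
\|\partial_x\Phi_j\|_j+\|\partial_x\partial_\xi\Phi_j\|_j+\|\partial_\xi^2\Phi_j\|_j\lesssim1,\qquad\|\partial_x^2\Phi_j\|_j\lesssim M.
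\end{equation}
For $j\ge1$ it gives the better bounds
\begin{equation}\label{ph2}
\|\partial_\xi\Phi_j\|_j\lesssim\mu_{j-1}^{-1-\beta},\qquad\|\partial_x\partial_\xi\Phi_j\|_j+\|\partial_\xi^2\Phi_j\|_j\lesssim\mu_0^{-\beta}.
\end{equation}
The bound on $\partial_\xi^2\Phi_j$ in \eqref{ph2} follows from the one on $\partial_\xi\Phi_j$, as $\mu_{j-1}\rho_j\ge1$. All these estimates remain true with any number of derivatives in place of $N_0$.

Let $\cA$ be the space of amplitudes that can be written as superpositions
$$
b(x,\xi)=\int c_\nu(x)\prod_{j=0}^Jb_{j,\nu}(x,\xi)\,d\nu.
$$
Its norm is the infimum of $\int\|c_\nu\|_{L^\infty}\prod_j\|b_{j,\nu}\|_j\,d\nu$ over such representations. Then $\|bb'\|_\cA\lesssim\|b\|_\cA\|b'\|_\cA$.

Suppose that $w=c(x)+\sum_jw_j$ is real and vector valued, with $\|w_j\|_j\lesssim1$. Then for $F\in C_c^\infty$,
\begin{equation}\label{compose}
\|F(w)\|_\cA\le C_F.
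\end{equation}
This follows from Fourier inversion for $F$, since $\|e^{i\nu\cdot w_j}\|_j\lesssim\la\nu\ra^{N_0}$.

\subsection{$L^2$ bounds}

\begin{lemma}\label{lem:L2}
$\|W[b]\|_{L^2\to L^2}\lesssim\|b\|_\cA$.
\end{lemma}

\begin{proof}
We may assume that $b=b_0\cdots b_J$ with $\|b_j\|_j\le1$. We have $|\partial_\xi\Phi-x|\lesssim1$. So for $|x-y|\ge C$, integration by parts in $\xi$ bounds the kernel of $W[b]$ by
$$
C\lambda^n(\lambda\rho_0|x-y|)^{-N_0}\lesssim|x-y|^{-N_0}.
$$
We may therefore assume that $b_0$ is supported where $x$ lies in a ball of unit radius. We also absorb $\psi_3$ into $b_0$. Put $\Phi_{\le j}=\Phi_0+\dots+\Phi_j$ and
$$
T_jG(x)=\lambda^{n/2}\int e^{i\lambda\Phi_{\le j}(x,\xi)}\,(b_0\cdots b_j)(x,\xi)\,G(\xi)\,d\xi.
$$
We show by induction on $j$ that $T_j$ is bounded on $L^2$. The case $j=J$ is the lemma.

Partition $\xi$-space into cubes $Q$ of side $r_j=\lambda^{-\delta}\rho_j$, with centers $\xi_Q$, and let $G_Q=G\,1_Q$. Note that $\lambda r_j=\lambda^\delta\mu_j$. By \eqref{e1} and \eqref{ph2}, the matrix $\partial_x\partial_\xi\Phi_{\le j}$ is close to the identity. Hence the function $\phi(x)=\Phi_{\le j}(x,\xi)-\Phi_{\le j}(x,\eta)$ satisfies
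$$
|\partial_x\phi|\ge\tfrac12|\xi-\eta|,\qquad|\partial_x^l\phi|\lesssim\mu_j^{l-1}|\xi-\eta|\quad(l\ge1).
$$
If $|\xi-\eta|\ge r_j$, each integration by parts in $x$ in the kernel of $T_j^*T_j$ gains a factor $\mu_j/(\lambda r_j)=\lambda^{-\delta}$. After $N_0$ steps, the kernel is seen to be $O(1)$ for such $\xi,\eta$. Separating adjacent from nonadjacent cubes, we obtain
$$
\|T_jG\|_{L^2}^2\lesssim\|G\|_{L^2}^2+\sum_Q\|T_jG_Q\|_{L^2}^2.
$$
It remains to bound $T_j$ on a single cube.

Suppose that $j\ge1$. By \eqref{ph2}, $\lambda r_j\|\partial_\xi\Phi_j\|_j\lesssim\lambda^{2\delta}\mu_0^{-\beta}\le1$. Thus on $2Q$ the function
$$
e^{i\lambda(\Phi_j(x,\xi)-\Phi_j(x,\xi_Q))}\,b_j(x,\xi)
$$
has bounded derivatives up to order $N_0$ in the variable $(\xi-\xi_Q)/r_j$, uniformly in $x$. Cut it off to $2Q$ and expand in a Fourier series. For $\xi\in Q$ this gives
$$
e^{i\lambda\Phi_j}b_j=\sum_{m\in\mathbb Z^n}c_m(x)\,e^{i\pi m\cdot\xi/r_j},\qquad\sum_m\|c_m\|_{L^\infty}\lesssim1.
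$$
Consequently $\|T_jG_Q\|_{L^2}\lesssim\|T_{j-1}\|\,\|G_Q\|_{L^2}$.

If $j=0$, then $\lambda r_0^2=1$. By \eqref{ph1}, the same expansion applies after we subtract from $\Phi_0$ its first order Taylor polynomial in $\xi$ at $\xi_Q$. We are left with the operator
$$
G\mapsto\lambda^{n/2}\int e^{i\lambda\xi\cdot\partial_\xi\Phi_0(x,\xi_Q)}\,G(\xi)\,d\xi.
$$
This is bounded by Plancherel's theorem, since $x\mapsto\partial_\xi\Phi_0(x,\xi_Q)$ is bilipschitz.
\end{proof}

The case $j=0$ is an instance of the theorem of Asada and Fujiwara \cite{AF}.

\subsection{The error in the eikonal equation}

\begin{lemma}\label{lem:err}
$\|\partial_t\Phi+p(t,x,\partial_x\Phi)\|_\cA\lesssim\lambda^{-1-\beta/16}\,\Mb(t)^2$.
\end{lemma}

\begin{proof}
Fix $t$, and regard $z=(\g,\partial_x\varphi)$ as a function of $(x,\xi)$. Then $\partial_t\varphi=-H(z)$. Writing $\nabla$ for the gradient in $(x,\xi)$, we have by Theorem \ref{thm:eik} and \eqref{half}
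$$
\|z\|_{C^{1/2}}\lesssim1,\qquad\|\nabla z\|_{C^\beta}\lesssim\Mb.
$$
All arguments of $H$ below lie within $O(c_0)+o(1)$ of $(\m,\xi)$. So we may modify $H$ elsewhere and assume that $H\in C_c^\infty$.

Let $S$ be either $S^x_{1/\mu}$ or $S^x_{1/\mu}S^\xi_{1/\mu}$. We claim that
\begin{equation}\label{cet}
\begin{split}
|Sz-z|&\lesssim\Mb\mu^{-1-\beta},\\
\bigl|S(H(z))-H(z)-H'(z)(Sz-z)\bigr|&\lesssim\Mb^2\mu^{-2-\beta}.
\end{split}
\end{equation}
Indeed, an increment $v$ of size $O(\mu^{-1})$ in the variables produces an increment
$$
\Delta z=\nabla z\cdot v+O(\Mb\mu^{-1-\beta}),\qquad|\Delta z|\lesssim\min(\Mb\mu^{-1},\mu^{-1/2}).
$$
The first bound in \eqref{cet} follows from the vanishing of the first moments. For the other, expand $H$ to second order. The remainder is $O(|\Delta z|^3)=O(\Mb^2\mu^{-5/2})$. The quadratic term is a quadratic form in $v$, which is annihilated by the mollifier, plus $O(\Mb^2\mu^{-2-\beta})$. This proves the claim.

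Put
$$
\zeta_j=\Pi_jz,\qquad z_j=\zeta_0+\dots+\zeta_j=(S_j\g,\partial_x\Phi_{\le j}),\qquad\bar z_j=S^x_{\rho_j}S^\xi_{\rho_j}z.
$$
Since $\rho_j\ge\rho_0=\mu_0^{-1}$, both $\|\bar z_j\|_0$ and $\|\bar z_j\|_j$ are $O(1)$. Also $\|\zeta_j\|_j\lesssim1$. For $j\ge1$, \eqref{Pij} and the Lipschitz bound on $z$ give
\begin{equation}\label{zeta}
\|\zeta_j\|_j\lesssim\Mb\mu_{j-1}^{-1-\beta},\qquad\|\zeta_0-\bar z_j\|_0\lesssim\Mb\rho_j.
\end{equation}

As $\partial_t\Phi_j=-\Pi_j(H(z))$, the quantity to be estimated equals
$$
\bigl[H(\g,\partial_x\Phi)-H(z_J)\bigr]+F_0+\sum_{j=1}^J(F_j+F_j'),
$$
where
\begin{align*}
F_0&=H(\zeta_0)-\Pi_0(H(z)),\\
F_j&=H'(\bar z_j)\zeta_j-\Pi_j(H(z)),\\
F_j'&=H(z_j)-H(z_{j-1})-H'(\bar z_j)\zeta_j.
\end{align*}

The term in brackets is the product of $\g-S_J\g$, which is a function of $x$ alone, with an average of values of $H_\g$. By \eqref{compose}, its norm in $\cA$ is $O(\Mb\mu_J^{-1-\beta})$.

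By Taylor's formula, $F_j'$ is an average over $0\le\vartheta,\vartheta'\le1$ of
$$
H''(\bar z_j+\vartheta'w)[w,\zeta_j],\qquad w=z_{j-1}+\vartheta\zeta_j-\bar z_j.
$$
From \eqref{zeta} and $\mu_0^{-1}\le\rho_j$ we get $\|w\|_\cA\lesssim\Mb\rho_j$. So \eqref{compose} gives $\|F_j'\|_\cA\lesssim\Mb^2\rho_j\mu_{j-1}^{-1-\beta}$. By \eqref{scales}, these two kinds of terms are acceptable.

It remains to treat $F_j$ for $0\le j\le J$. By \eqref{cet}, $|F_0|\lesssim\Mb^2\mu_0^{-2-\beta}$. For $j\ge1$, apply \eqref{cet} to $S_j$ and $S_{j-1}$ and subtract. This gives
$$
\Pi_j(H(z))=S^\xi_{\rho_j}\bigl[H'(z)\,(S_j-S_{j-1})z\bigr]+O(\Mb^2\mu_0^{-2-\beta}).
$$
If $|\xi'-\xi|\le\rho_j$, then $|z(x,\xi')-\bar z_j(x,\xi)|\lesssim\Mb\rho_j$. Hence the first term on the right equals $H'(\bar z_j)\zeta_j+O(\Mb^2\rho_j\mu_{j-1}^{-1-\beta})$. By \eqref{scales}, for every $j$ we thus have
$$
|F_j|\lesssim\Mb^2\lambda^{-1-\beta/8}.
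$$
On the other hand, since $z$ is bounded, all derivatives of $F_j$ in the scaled variables $(\mu_jx,\xi/\rho_j)$ are $O(1)$. Both bounds hold on an annulus larger than the one used to define $\|\cdot\|_j$. We interpolate between the sup norm and a $C^{N_1}$ norm in the scaled variables. For $N_1$ large enough this gives $\|F_j\|_j\lesssim\Mb^2\lambda^{-1-\beta/16}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:par}]
Only the last assertion remains. By \eqref{calc} and Lemma \ref{lem:L2}, we may replace $P$ by $\lambda\Op(p\psi_4)$, with an error of norm $O(M(t))$. Write
$$
\Op(p\psi_4)v(x)=\int k(x,y)\,v(x-y/\lambda)\,dy,
$$
where $k$ decreases rapidly in $y$, uniformly in $x$. Then
$$
e^{-i\lambda\Phi}\Op(p\psi_4)e^{i\lambda\Phi}=\int k(x,y)\,e^{-iy\cdot\partial_x\Phi}\,e^{iR}\,dy,
$$
where $R=\sum_jR_j$ and
$$
R_j=\lambda\bigl(\Phi_j(x-y/\lambda,\xi)-\Phi_j(x,\xi)\bigr)+y\cdot\partial_x\Phi_j(x,\xi).
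$$
By \eqref{ph1}, $\|R_j\|_j\lesssim\min(|y|,\lambda^{-1}M|y|^2)$. Since $e^{iR}-1=iR\int_0^1e^{i\vartheta R}\,d\vartheta$, we get
$$
\bigl\|e^{-iy\cdot\partial_x\Phi}(e^{iR}-1)\bigr\|_\cA\lesssim\lambda^{-1}M\la y\ra^C.
$$
If $e^{iR}$ is replaced by $1$, the integral equals $(p\psi_4)(t,x,\partial_x\Phi)$. For $\xi\in\supp\psi_3$ this is $p(t,x,\partial_x\Phi)$. Lemmas \ref{lem:L2} and \ref{lem:err} therefore give
$$
\|(D_t+P)W(t)\|\lesssim M(t)+\lambda^{-\beta/16}\,\Mb(t)^2.
$$
Integrate in $t$ and use \eqref{norm}.
\end{proof}

\section{Dispersive estimates and the Strichartz inequality}\label{sec:disp}

This section proves Proposition \ref{prop:half}, and with it Theorems \ref{thm:main} and \ref{thm:lip}. We prove pointwise decay only for the parametrix, and only at time separation comparable to one. Shorter times are reached by rescaling, which makes the error of the parametrix smaller.

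\begin{lemma}\label{lem:disp}
If $t,t'\in[0,1]$ and $|t-t'|\ge\frac14$, then
$$
\|W(t)W(t')^*\|_{L^1\to L^\infty}\lesssim\lambda^{\frac{n+1}2}.
$$
\end{lemma}

\begin{proof}
The kernel is
$$
\Bigl(\frac\lambda{2\pi}\Bigr)^n\int e^{i\lambda\phi(\xi)}\psi_3(\xi)^2\,d\xi,\qquad\phi(\xi)=\Phi(t,x,\xi)-\Phi(t',y,\xi).
$$
By \eqref{e2} and \eqref{ph2}, $\partial_\xi^2\phi=-(t-t')\partial_\xi^2|\xi|+O(c_0)+o(1)$. By \eqref{ph1}, $|\partial_\xi^l\phi|\lesssim\lambda^{(l-2)/2}$ for $l\ge2$.

Localize $\xi$ to a small ball, and rotate so that the ball is centered on the $\xi_n$ axis. For fixed $\xi_n$, the Hessian of $\phi$ in $\xi'$ is then uniformly definite. Let $\xi'_*$ minimize $|\partial_{\xi'}\phi|$ on this slice of the closed ball. Then $|\partial_{\xi'}\phi|\gtrsim|\xi'-\xi'_*|$. In the variable $\eta=\lambda^{1/2}(\xi'-\xi_*')$, the phase $\lambda\phi$ has gradient $\gtrsim|\eta|$, and its derivatives of order two and higher are bounded. Integration by parts in the region $|\eta|\ge1$ shows that the $\xi'$ integral is $O(\lambda^{-(n-1)/2})$.
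\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:half}]
The case $q=\infty$, $r=2$ is trivial. Let $\Lambda$ be a large constant. By Bernstein's inequality we may assume that $\lambda\ge8\Lambda$. Let $\cS$ be the norm of $f\mapsto\Psi_1E(t,0)f$ from $L^2$ to $L^qL^r$. It is finite, again by Bernstein's inequality, and $\cS^2$ is the norm on $L^{q'}L^{r'}\times L^{q'}L^{r'}$ of the form
\begin{equation}\label{form}
\iint\bigl\la\Psi_1E(t,t')\Psi_1F(t'),G(t)\bigr\ra\,dt'\,dt.
\end{equation}

For dyadic $\tau$ with $\Lambda/\lambda\le\tau\le\frac14$, consider the squares $I\times I'$, where $I$ and $I'$ are dyadic intervals of length $\tau$ that do not touch but whose parents do. These squares have disjoint interiors. They cover $[0,1]^2$ except for a set on which $|t-t'|\le4\Lambda/\lambda$. By the inequalities of Bernstein and Young, that set contributes at most $C\Lambda^{2/q}\lambda^{2s}$ to the norm of \eqref{form}.

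Fix a square, and let $\tilde I$ be the convex hull of $I\cup I'$. Its length $\ell$ is $3\tau$ or $4\tau$, and $|t-t'|\ge\ell/4$ on the square. Rescale space and time by $\ell$, so that $\tilde I$ becomes $[0,1]$. The frequency becomes $\lambda\ell$, and \eqref{norm} can be arranged with $\e=2c_0\ell^{1/2}$. Apply Theorem \ref{thm:par} and Lemma \ref{lem:disp}, and scale back. We obtain a time $t_0\in\tilde I$ and uniformly $L^2$ bounded operators $W(t)$, $t\in\tilde I$, such that $W(t_0)=\Psi_3$ and
\begin{gather}
\int_{\tilde I}\|(D_t+P)W(t)\|\,dt\lesssim\eta_\tau:=c_0\tau^{1/2}+(\lambda\tau)^{-\beta/16},\label{w1}\\
\|W(t)W(t')^*\|_{L^1\to L^\infty}\lesssim\lambda^{\frac{n+1}2}|t-t'|^{-\frac{n-1}2},\qquad(t,t')\in I\times I'.\label{w2}
\end{gather}

We have $\Psi_1E(t,t_0)=\Psi_1W(t)+\Psi_1R(t)$, where
$$
R(t)=E(t,t_0)\Psi_3-W(t)+\Psi_2E(t,t_0)(1-\Psi_3).
$$
Here $R(t_0)=0$. By \eqref{calc}, $\|[P,\Psi_2]\|\lesssim M(t)$. With \eqref{w1} this gives $\int_{\tilde I}\|(D_t+P)R\|\,dt\lesssim\eta_\tau$. Duhamel's formula and the definition of $\cS$ now show that
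\begin{equation}\label{w3}
\|\Psi_1R\|_{L^2\to L^q(\tilde I;L^r)}\lesssim\eta_\tau\cS,\qquad\|\Psi_1W\|_{L^2\to L^q(\tilde I;L^r)}\lesssim\cS.
\end{equation}

On the square, write $E(t,t')=E(t,t_0)E(t',t_0)^*$. By \eqref{w3}, replacing $E(t,t')$ by $W(t)W(t')^*$ in \eqref{form} produces an error of at most
$$
C\eta_\tau\cS^2\,\|F\|_{L^{q'}(I';L^{r'})}\|G\|_{L^{q'}(I;L^{r'})}.
$$
Each interval occurs in boundedly many squares of a given size, and $q'\le2$. So we can sum over those squares by the Cauchy--Schwarz inequality. Moreover
$$
\sum_\tau\eta_\tau\lesssim c_0+\Lambda^{-\beta/16}.
$$
If $c_0$ is small and $\Lambda$ is large, the total error therefore has norm at most $\frac12\cS^2$. This choice does not depend on $q$ or $r$.

Let $B_\tau(F,G)$ be the sum, over the squares of size $\tau$, of the forms with kernel $\Psi_1W(t)W(t')^*\Psi_1$. It remains to show that $\sum_\tau B_\tau$ has norm $O(\lambda^{2s})$.

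Suppose first that $q>2$. Interpolating \eqref{w2} with the $L^2$ bound shows that the kernel maps $L^{r'}$ to $L^r$ with norm $O(\lambda^{2s}|t-t'|^{-2/q})$. The Hardy--Littlewood--Sobolev inequality gives the result.

If $q=2$, then $n\ge4$, and we argue as in Keel and Tao \cite{KT}. Put $\vartheta=1-\frac1{r_1}-\frac1{r_2}$, and consider the estimate
\begin{equation}\label{kt}
|B_\tau(F,G)|\lesssim\lambda^{\frac{n+1}2\vartheta}\,\tau^{1-\frac{n-1}2\vartheta}\,\|F\|_{L^2L^{r_1'}}\|G\|_{L^2L^{r_2'}}.
\end{equation}
For $r_1=r_2=\infty$ it follows from \eqref{w2}. Suppose that one exponent is $2$ and the other lies in $[2,r)$. Then it follows from H\"older's inequality in time, the $L^2$ bound on $W$, and the second bound in \eqref{w3} for the nonendpoint exponents, where we now know that $\cS\lesssim\lambda^s$. By interpolation, \eqref{kt} holds for all $(r_1,r_2)$ near $(r,r)$. After scaling by $\lambda$, this is the conclusion of \cite[Lemma 4.1]{KT}. The real interpolation argument of \cite[\S6]{KT} uses only these bounds, and gives
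$$
\sum_\tau|B_\tau(F,G)|\lesssim\lambda^{2s}\|F\|_{L^2L^{r'}}\|G\|_{L^2L^{r'}}.
$$

In both cases $\cS^2\le C\lambda^{2s}+\frac12\cS^2$, and the proposition follows.
\end{proof}

\section{Loss for bounded Ricci curvature}\label{sec:counter}

In this section we prove Theorem \ref{thm:counter}. The metrics are pp-waves whose Weyl curvature is of size $k$ near one null geodesic. Being trace free, this curvature defocuses in some direction at each instant. We make it oscillate so that on average it focuses in all directions, as in the Paul ion trap.

Let $x^\pm=t\pm x_n$ and $x'=(x_1,\dots,x_{n-1})$. For a function $V(x^-,x')$ consider the metric
$$
\g=-dx^-dx^++V\,(dx^-)^2+|dx'|^2.
$$
Then
$$
\Box_\g=-4\partial_-\partial_+-4V\partial_+^2+\Delta_{x'},\qquad\Ric(\g)=-\tfrac12\Delta_{x'}V\,(dx^-)^2.
$$

The monodromy matrix of Mathieu's equation $Y''=\kappa\cos(\vartheta)Y$ has determinant one and trace $2-2\pi^2\kappa^2+O(\kappa^3)$. Fix a small $\kappa>0$. Then all solutions and their derivatives are bounded on $\re$; see also \cite{MW}. Choose a complex solution with $\operatorname{Im}(Y'\overline Y)=-1$. Then $|Y|\approx1$.

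Let $\theta\in C_c^\infty(B_2)$ equal one on $B_1$. Define $\g_k$ by taking
$$
V=\sum_{l=k+1}^{2k}\theta(2^lx')\sum_{j=1}^{n-1}\kappa\cos(\vartheta_j)\,x_j^2,\qquad\vartheta_j=\sqrt k\,x^-+\frac{2\pi j}{n-1}.
$$
The term with index $l$ has $C^{1,\alpha}$ norm $O(2^{-l(1-\alpha)})$, so $\g_k\to\m$ in $C^{1,\alpha}$. Since $n\ge3$, we have $\sum_j\cos\vartheta_j=0$, and the inner sum is harmonic in $x'$. The Laplacian of the term with index $l$ is therefore bounded and supported in $2^{-l}\le|x'|\le2^{1-l}$. Hence $\Ric(\g_k)$ is bounded uniformly in $k$.

For $|x'|\le4^{-k}$ we have $V=k\kappa\sum_j\cos(\vartheta_j)x_j^2$. Put
$$
\Gamma_j=-\sqrt k\,\frac{Y'(\vartheta_j)}{Y(\vartheta_j)},\qquad b=\prod_jY(\vartheta_j)^{-1/2},\qquad\phi=x^++\sum_j\Gamma_jx_j^2.
$$
Then $\partial_-\Gamma_j=\Gamma_j^2-k\kappa\cos\vartheta_j$ and $2\partial_-b=b\sum_j\Gamma_j$. These are the eikonal and transport equations for $\phi$ and $b$, and also $\Box_{\g_k}b=0$. It follows that, for any entire function $F$, the function $w=b\,F(\lambda\phi)$ solves $\Box_{\g_k}w=0$ in $|x'|\le4^{-k}$.

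Take $F(z)=\int e^{i\nu z}\chi(\nu)\,d\nu$, where $\chi\in C_c^\infty((1,2))$ is nonnegative and not identically zero. Then $F$ and its derivatives decrease rapidly in the closed upper half plane, and $F'(0)\ne0$. Since $|\Gamma_j|\approx\operatorname{Im}\Gamma_j\approx\sqrt k$, at each time $w$ is concentrated on the set
$$
|x^+|\lesssim\lambda^{-1},\qquad|x'|\lesssim(\lambda\sqrt k)^{-1/2}.
$$
The volume of this set is comparable to $v=\lambda^{-\frac{n+1}2}k^{-\frac{n-1}4}$.

Let $u$ be $w$ multiplied by smooth cutoffs to $|t|\le\frac12$, to $|x^+|\le\frac18$, and to $|x'|\le\frac12\,4^{-k}$, each equal to one on the middle half of its range. Take $\lambda$ large, depending on $k$. The last two cutoffs then produce negligible errors, and with constants independent of $k$,
$$
\|\partial u(0,\cdot)\|_{L^2}+\|\Box_{\g_k}u\|_{L^1L^2}\lesssim\lambda v^{1/2}.
$$
For $|t|\le\frac14$, the function $f=\partial_+u(t,\cdot)$ satisfies $\|f\|_{L^r}\gtrsim\lambda v^{1/r}$ and $\|\la D\ra f\|_{L^r}\lesssim\lambda^2v^{1/r}$. By interpolation, $\|\la D\ra^{-s}f\|_{L^r}\gtrsim\lambda^{1-s}v^{1/r}$. The constant in \eqref{strich} is therefore at least a fixed multiple of
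$$
\lambda^{-s}v^{\frac1r-\frac12}=k^{\frac{n-1}4(\frac12-\frac1r)}=k^{\frac1{2q}}.
$$
This proves Theorem \ref{thm:counter}. \qed

\end{document}
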